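\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\de}{d}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}^\infty}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{question}{Question}[section]

\begin{document}

\title{Nonlinear and asymptotic distortion of the Hilbert sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A metric space is \emph{oscillation stable} if each bounded uniformly continuous real function on it varies arbitrarily little on some isometric copy of the space inside itself. The Urysohn sphere has this property. By the theorem of Odell and Schlumprecht, the Hilbert sphere $\Sp$ does not. We give a short combinatorial proof of their theorem, and show that the obstruction depends only on the uniform structure.

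\begin{thm*}
If\/ $\Sp$ embeds uniformly into a metric space $\mathrm M$ and $\mathrm M$ embeds uniformly into $\ell_2$, then $\mathrm M$ is not oscillation stable. (Theorem \ref{thm:final}.)
\end{thm*}

We also solve a problem of Halbeisen and Odell: for $1<p<\infty$ and every $N$ there is an equivalent norm on $\ell_p$ for which every asymptotic model, and hence every spreading model, contains an almost isometric copy of $\ell_\infty^N$. (Theorem \ref{thm:models}.)
\end{abstract}

\maketitle

\section{Basic notions and facts}

This section fixes the terminology. The background and the results are described in Section \ref{sect:intro}. Banach spaces are real, $\N=\{1,2,\dots\}$, and $\Sp$ is the unit sphere of $\ell_2$.

\begin{defin}
A \emph{copy} of a metric space $\mathrm M=(M;\de)$ is the image of an isometric embedding of\/ $\mathrm M$ into itself. The space is \emph{oscillation stable} if, whenever $F:M\to\mathbb R$ is bounded and uniformly continuous and $\eps>0$, there is a copy on which $F$ has oscillation less than $\eps$.
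\end{defin}

An equivalent requirement is that for every finite colouring and every $\eps>0$ the $\eps$-neighbourhood of some colour class contains a copy \cite{Sa2}.

\begin{defin}
A \emph{modulus} is a nondecreasing function $\omega:[0,\infty)\to[0,\infty]$ with $\lim_{t\to0}\omega(t)=0$. A map $\varphi$ \emph{has modulus} $\omega$ if $\de(\varphi x,\varphi y)\le\omega(\de(x,y))$ for all $x,y$. A \emph{uniform embedding} is a uniformly continuous injection whose inverse is uniformly continuous.
\end{defin}

The next notion is due to Halbeisen and Odell \cite{HO}.

\begin{defin}\label{defin:model}
Let $X$ be a reflexive Banach space. A basic sequence $(e_n)$ is an \emph{asymptotic model} of $X$ if there are normalized weakly null sequences $(x^n_j)_{j}$ in $X$, one for each $n\in\N$, such that for all $m$ and all scalars $c_n$
\[
\Big\|\sum_{n\le m}c_ne_n\Big\|=\lim_{\substack{j_1<\dots<j_m\\ j_1\to\infty}}\Big\|\sum_{n\le m}c_nx^n_{j_n}\Big\|.
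\]
It is a \emph{spreading model} if the same sequence is used for all $n$.
\end{defin}

In \cite{HO} the sequences $(x^n_j)_j$ are required to be basic. In a reflexive space this makes them weakly null, so all asymptotic models in the sense of \cite{HO} are covered.

Most of the work is done with measures. Let $\cP$ be the set of finitely supported probability measures on $\N$, with the $\ell_1$-norm $\|\cdot\|$. We write $\delta_k$ for the point mass at $k$, $\pi_*h$ for the image of $h$ under a map $\pi$, and $h\{\dots\}$ for the mass of the set of $k\in\supp h$ satisfying a condition. The \emph{overlap} of $h$ and $h'$ is $\|h\wedge h'\|$, the mass of their pointwise minimum. H\"older's inequality, applied separately on $\{h\le h'\}$ and on its complement, gives:

\begin{fact}\label{fact:holder}
If $h,h'\in\cP$ have overlap at most $\eps$ and $1<p<\infty$, then
\[
\sum_k h(k)^{1/p}\,h'(k)^{1-1/p}\le\eps^{1/p}+\eps^{1-1/p}.
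\]
\end{fact}

\begin{defin}
A sequence $(u_j)$ in $\cP$ \emph{escapes} if $\min\supp u_j\to\infty$. A statement holds \emph{for sparse} $(j_1,\dots,j_m)$ if it holds whenever $j_1$ is large enough, $j_2$ is large enough in terms of $j_1$, and so on.
\end{defin}

\section{Introduction}\label{sect:intro}

The Ramsey theory of the Hilbert sphere is framed by two theorems.

\begin{thm*}[Milman \cite{Mi}]
For every modulus $\omega$, every $k$ and every $\eps>0$ there is an $n$ such that each real function with modulus $\omega$ on the sphere of $\ell_2^n$ has oscillation less than $\eps$ on the sphere of some $k$-dimensional subspace.
\end{thm*}

\begin{thm*}[Odell--Schlumprecht \cite{OS}]
$\Sp$ is not oscillation stable.
\end{thm*}

Kechris, Pestov and Todorcevic \cite{KPT} placed these results in the general setting of homogeneous spaces, and a positive theory followed. The Urysohn sphere is oscillation stable by the work of Lopez-Abad, Nguyen Van Th\'e and Sauer \cite{LN,NS}. Sauer \cite{Sa2} extended this to all bounded uncountable Urysohn metric spaces. Bice, de Rancourt, Hubi\v cka and Kone\v cn\'y \cite{BRHK} later derived the case of the sphere from the Carlson--Simpson theorem.

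Two questions motivate that work. One is to decide which metric spaces are oscillation stable \cite{Sa1}. The other, recalled in \cite{BRHK}, is to find a combinatorial explanation of the Odell--Schlumprecht theorem. The proof in \cite{OS} transfers sets from a Banach space of Tsirelson type through an entropy map. It applies to the metric space $\Sp$ because the copies of $\Sp$ happen to be spheres of linear subspaces. So it gives no information about bi-Lipschitz copies of $\Sp$, or about other metrics on $\Sp$ with the same uniformly continuous functions.

Sections \ref{sect:depth} and \ref{sect:OS} give a combinatorial proof of the Odell--Schlumprecht theorem. Our main result removes linearity from its statement.

\begin{thm*}[Theorem \ref{thm:nonlinear} for $\ell_2$]
For every $c>0$ there is an $\eps>0$ with the following property. For every modulus $\omega$ there are sets $A,B\subseteq\Sp$, at distance at least $\eps$, such that the range of $\varphi$ meets both $A$ and $B$ whenever $\varphi:\Sp\to\Sp$ has modulus $\omega$ and sends orthogonal vectors to points at distance at least $c$.
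\end{thm*}

It follows that no metric space which is uniformly bi-embeddable with $\Sp$ is oscillation stable. No homogeneity is assumed, and nothing has to be known about the isometries of the space. The theorem remains true when the target is the ball of any $\ell_p$-sum of finite-dimensional spaces.

The method also settles a linear problem. Odell and Schlumprecht showed that $\ell_p$, $1<p<\infty$, can be renormed so that every infinite-dimensional subspace is far from $\ell_p$; see also Maurey \cite{Ma}. The vectors which witness this are sums of averages, where the length of each average depends on the supports of the earlier ones. Such vectors are not available in a spreading model or an asymptotic model. Halbeisen and Odell \cite{HO} asked whether for every $C>1$, or even for some $C>1$, there is an equivalent norm on $\ell_p$ with no asymptotic model $C$-equivalent to the unit vector basis of $\ell_p$. The answer is yes for every $C$.

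\begin{thm*}[Theorem \ref{thm:models}]
Let $1<p<\infty$, $N\in\N$ and $\theta>0$. There is an equivalent norm on $\ell_p$ such that every asymptotic model has $N$ successive blocks $(1+\theta)$-equivalent to the unit vector basis of $\ell_\infty^N$.
\end{thm*}

All proofs rest on the \emph{depth functions} of Section \ref{sect:depth}. They record the depths of the leaves in the trees which define Tsirelson's space \cite{Ts,FJ}, in the modified form due to Johnson \cite{Jo}. Minimizing the mean depth of a measure is a discrete counterpart of the entropy optimization in \cite{OS}. The principle that a tree with few branches cannot follow a long average is familiar from \cite{Sch}, and in connection with spreading models from \cite{OS2,AOST}. What we add is the use of the \emph{number of trees} needed to reach the least depth. Measures for which these numbers are very different are almost disjoint.

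For the main result this number is localized. Section \ref{sect:labels} attaches to each point in the support of a measure a family of smaller integers, its \emph{labels}, whose distribution changes little when the measure is perturbed. Section \ref{sect:trees} constructs measures on which a nonlinear map can be tested. The pruning argument there is of a standard kind, compare \cite{LT}, and testing nonlinear maps on sparse sets of integers is in the spirit of \cite{KR}. In Section \ref{sect:maps} we compare two tests. On the image of a long average, repeated labelling moves most points to the left of the whole support. On the image of a suitable iterated average, it does not.

\section{Depth functions}\label{sect:depth}

For $f:\N\to\{0,1,2,\dots,\infty\}$ let $\dom f=\{k\mid f(k)<\infty\}$. To \emph{restrict} $f$ to a set is to replace its values outside that set by $\infty$.

\begin{defin}\label{defin:depth}
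$\cT$ is the smallest set of such functions for which:
\begin{enumerate}
\item $\cT$ contains the constant $\infty$ and, for each $k$, the function with domain $\{k\}$ and value $0$.
\item If $f_1,\dots,f_n\in\cT$ have their domains in $[n,\infty)$, then $1+\min_if_i\in\cT$.
\end{enumerate}
$\cT_n$ is the set of pointwise minima of $n$ members of $\cT$.
\end{defin}

The sets $\cT_n$ increase with $n$ and are closed under restriction. If $g\in\cT_n$ and $\dom g\subseteq[n,\infty)$, then $g+1\in\cT$. Using (2) repeatedly with $n=2$ shows that each finite subset of $[2,\infty)$ is the domain of a member of $\cT$.

\begin{lem}\label{lem:start}
For $g\in\cT_n$ there are at most $n$ integers, called the \emph{starting points} of $g$, and functions $g^{[1]}\ge g^{[2]}\ge\cdots$ with $g^{[x]}\in\cT_{nx}$, such that
\[
g^{[x]}(k)=g(k)-1\quad\text{if $k>x$ and $(x,k]$ contains no starting point.}
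\]
\end{lem}
\begin{proof}
Write $g=\min_{i\le n}f_i$ with $f_i\in\cT$. The starting points are the minima of the nonempty sets $\dom f_i$. Consider those $f_i$ which are formed by rule (2) and have $\min\dom f_i\le x$. Each is formed from at most $x$ members of $\cT$. Let $g^{[x]}$ be the minimum of all these members. If $k$ is as stated and $f_i(k)<\infty$, then $\min\dom f_i\le x<k$, so $f_i$ is among the functions considered.
\end{proof}

For $h\in\cP$ supported in $[2,\infty)$ and $R\in\N$ let
\[
\Phi_R(h)=\min\Big\{\sum_{k\in\supp h}h(k)f(k)\ \Big|\ f\in\cT_R,\ \dom f=\supp h\Big\}.
\]
A function attaining the minimum is \emph{$R$-optimal} for $h$. The numbers $\Phi_R(h)$ are nonincreasing in $R$. Adding $1$ to an $n$-optimal function shows that
\begin{equation}\label{eq:one}
\Phi_1(h)-\Phi_n(h)\le1\qquad\text{if }n\le\min\supp h.
\end{equation}
If $f$ is $R$-optimal, then comparing it with the restriction of $\min(f,g)$ to $\supp h$ gives
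\begin{equation}\label{eq:gain}
h\{g<f\}\le\Phi_R(h)-\Phi_{R+n}(h)\qquad\text{for all }g\in\cT_n.
\end{equation}

\begin{defin}
An escaping sequence $(u_j)$ is \emph{$\eps$-settled}, with \emph{bound} $R$ and functions $f_j\in\cT_R$, if $\dom f_j=\supp u_j$ and for each $n$ and all sufficiently large $j$
\[
u_j\{g<f_j\}\le\eps\qquad\text{for all }g\in\cT_n.
\]
\end{defin}

\begin{lem}\label{lem:settle}
For $\eps>0$, every escaping sequence has an $\eps$-settled subsequence.
\end{lem}
\begin{proof}
By \eqref{eq:one} there is a subsequence along which $\Phi_1(u_j)-\Phi_n(u_j)$ converges, for every $n$, to some $\alpha_n\in[0,1]$. Choose $R$ with $\sup_n\alpha_n-\alpha_R<\eps$. Let $f_j$ be $R$-optimal for $u_j$ and apply \eqref{eq:gain}.
\end{proof}

\begin{lem}\label{lem:average}
Let $a,m\in\N$. For $r=1,\dots,m$ let $(u^r_j)_j$ be $\eps$-settled with functions $f^r_j$. Put
\[
h=\frac1m\sum_{r\le m}u^r_{j_r},\qquad f=\min_{r\le m}f^r_{j_r}.
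\]
For sparse $(j_1,\dots,j_m)$ the summands have disjoint supports, $f+1\in\cT$, and
\[
h\{g\le f\}\le\eps+\frac am\qquad\text{for all }g\in\cT_a.
\]
\end{lem}
\begin{proof}
Let $x_1$ be the sum of the $m$ bounds. Given $x_r$, take $j_r$ so large that $u^r_{j_r}$ is supported in $(x_r,\infty)$ and satisfies the inequality in the definition of a settled sequence for $n=ax_r$. Put $x_{r+1}=\max\supp u^r_{j_r}$. As $f\in\cT_{x_1}$, we have $f+1\in\cT$.

Let $g\in\cT_a$. At most $a$ of the intervals $(x_r,x_{r+1}]$ contain a starting point of $g$. On the support of $u^r_{j_r}$, for any other $r$, the condition $g\le f$ is equivalent to $g^{[x_r]}<f^r_{j_r}$. It therefore holds on a set of $u^r_{j_r}$-mass at most $\eps$.
\end{proof}

\section{The Odell--Schlumprecht theorem}\label{sect:OS}

For this section and the next, fix $\eps>0$ and let $t_i=2^{3^i}$ for $i\ge0$. Thus $t_{i+1}=t_i^3$.

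\begin{defin}
For $i\ge1$ let $D_i$ be the set of $h\in\cP$ for which there is an $f\in\cT_{t_i^2}$ with $\dom f=\supp h$ and $f+1\in\cT$ such that
\[
h\{g\le f\}\le\eps\qquad\text{for all }g\in\cT_{t_{i-1}^2}.
\]
\end{defin}

Taking $g$ with a one-point domain shows that $h(k)\le\eps$ for all $h\in D_i$ and all $k$.

\begin{lem}\label{lem:Ddisjoint}
If $h\in D_i$, $h'\in D_{i'}$ and $i<i'$, then $\|h\wedge h'\|\le2\eps$.
\end{lem}
\begin{proof}
Let $f,f'$ be the corresponding functions. Since $f\in\cT_{t_{i'-1}^2}$, we have $h'\{f\le f'\}\le\eps$. Since $f'+1\in\cT$, we have $h\{f'+1\le f\}\le\eps$. Every common point of the supports satisfies one of these two conditions.
\end{proof}

\begin{lem}\label{lem:Dlarge}
Every escaping sequence has a subsequence $(u_j)$ such that for all large $i$, with $m=t_i$, the average $\frac1m\sum_{r\le m}u_{j_r}$ belongs to $D_i$ for sparse $(j_1,\dots,j_m)$.
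\end{lem}
\begin{proof}
Take an $\eps/2$-settled subsequence, with bound $R$. Let $i$ be so large that $t_i\ge R$ and $t_{i-1}\ge2/\eps$. Apply Lemma \ref{lem:average} to $m$ copies of the subsequence, with $a=t_{i-1}^2$. Then $f\in\cT_{mR}\subseteq\cT_{t_i^2}$ and $a/m=1/t_{i-1}\le\eps/2$.
\end{proof}

These two lemmas prove the Odell--Schlumprecht theorem. Take $\eps=1/32$. Let $A$ be the set of $x\in\Sp$ whose coordinatewise square lies in some $D_i$ with $i$ even, and define $B$ in the same way with $i$ odd. By Lemma \ref{lem:Ddisjoint} and Fact \ref{fact:holder}, $|\langle x,y\rangle|\le1/2$ for $x\in A$ and $y\in B$. So $A$ and $B$ are at distance at least $1$.

A copy of $\Sp$ is the sphere of an infinite-dimensional subspace, and so contains an orthonormal sequence $(x_j)$. There are finitely supported unit vectors $y_j$ such that $\|x_j-y_j\|_2\to0$ and $(y_j^2)$ escapes. By Lemma \ref{lem:Dlarge}, vectors of the form $m^{-1/2}\sum_{r\le m}x_{j_r}$ come arbitrarily close to $A$ and arbitrarily close to $B$. Hence the distance to $A$ has oscillation at least $1$ on every copy.

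\section{Asymptotic models}\label{sect:models}

An asymptotic model involves infinitely many sequences, and their bounds $R$ may tend to infinity. We therefore record at each point how many trees are needed to reach it, and apply Section \ref{sect:OS} a second time to the distribution of this number. Put $\pi_0(l)=\lfloor l/2\rfloor$ and $\pi_1(l)=\lceil l/2\rceil$. If $|l-l'|\le1$, then $\pi_e(l)=\pi_e(l')$ for some $e\in\{0,1\}$.

\begin{defin}
Let $i\ge2$ be even with $t_i\ge1/\eps$. Then $E_i$ is the set of $h\in\cP$ for which there are a function $f$, with $\dom f=\supp h$ and $f+1\in\cT$, and a map $\iota:\supp h\to\{i,i+1,\dots\}$, such that:
\begin{enumerate}
\item[(E1)] $h\{g\le f\}\le\eps$ for all $g\in\cT_{t_{i-1}^2}$.
\item[(E2)] For each $l\ge i$ there is a $g\in\cT_{t_{l+1}^2}$ with $g\le f$ on $\{\iota\le l\}$.
\item[(E3)] $h\{g\le f,\ \iota\ge l\}\le1/t_l$ for all $g\in\cT$ and all $l>i$.
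\item[(E4)] For each $e\in\{0,1\}$ there are $\alpha\in[0,1]$ and $v\in D_i$ with
\[
\big\|(\pi_e\circ\iota)_*h-\alpha\delta_{i/2}-(1-\alpha)v\big\|\le\eps.
\]
\end{enumerate}
\end{defin}

\begin{lem}\label{lem:Edisjoint}
If $h\in E_i$, $h'\in E_{i'}$ and $i\ne i'$, then $\|h\wedge h'\|\le18\eps$.
\end{lem}
\begin{proof}
Let $f,\iota$ and $f',\iota'$ be the corresponding functions and put $w=h\wedge h'$. Condition (E1) for $h$ with $g=f'+1$, and for $h'$ with $g=f+1$, gives $w\{f\ne f'\}\le2\eps$.

Consider the points at which $f=f'$ and $\iota'\ge\iota+2$. Those with $\iota'=i'$ satisfy $\iota\le i'-2$. By (E2) for $h$ and (E1) for $h'$ they have $w$-mass at most $\eps$. Those with $\iota'>i'$ and $\iota=l$ have $w$-mass at most $t_{l+1}^2/t_{l+2}=1/t_{l+1}$, by (E2) for $h$ and (E3) for $h'$. The sum of these bounds over $l\ge i$ is at most $1/t_i\le\eps$. The same estimates hold with $h$ and $h'$ exchanged. Altogether $w\{|\iota-\iota'|\ge2\}\le6\eps$.

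For $e\in\{0,1\}$, the mass $w\{\pi_e\circ\iota=\pi_e\circ\iota'\}$ is at most the overlap of $(\pi_e\circ\iota)_*h$ and $(\pi_e\circ\iota')_*h'$. By (E4) and Lemma \ref{lem:Ddisjoint} this is at most
\[
2\eps+v'(i/2)+v(i'/2)+\|v\wedge v'\|\le6\eps.
\]
The two values of $e$ account for all points with $|\iota-\iota'|\le1$.
\end{proof}

\begin{lem}\label{lem:Elarge}
For each $n\in\N$ let $(u^n_j)_j$ be an escaping sequence, called a \emph{row}. After passing to a subsequence within each row and to a subsequence of the rows, the following holds for all large even $i$, with $m=t_i$. For sparse $(n_1,\dots,n_m,j_1,\dots,j_m)$ the average $\frac1m\sum_{r\le m}u^{n_r}_{j_r}$ belongs to $E_i$.
\end{lem}
\begin{proof}
We may assume that row $n$ is $\eps/2$-settled, with bound $R_n$ and functions $f^n_j$.

Fix $u=u^n_j$ and $f=f^n_j$, and say that $g$ \emph{covers} a point $k\in\supp u$ if $g(k)\le f(k)$. Choose $g_1,g_2,\ldots\in\cT$ in turn, each covering as much of the mass not yet covered as possible. Every $k\in\supp u$ is covered at some stage. Let $\rho(k)$ be the first such stage. The masses $u\{\rho=s\}$ are nonincreasing in $s$. Hence
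\begin{equation}\label{eq:greedy}
u\{g\le f,\ \rho\ge s\}\le u\{\rho=s\}\le1/s\qquad\text{for all }g\in\cT.
\end{equation}
Since $f\in\cT_{R_n}$, it follows that $u\{\rho\ge s\}\le R_n/s$. Put
\[
\kappa^n_j(k)=\max\big(\{2\}\cup\{l\mid t_l\le\rho(k)\}\big).
\]

For fixed $n$ the measures $(\kappa^n_j)_*u^n_j$ have uniformly small tails. So we may assume that they converge in norm to a probability measure $\nu_n$. Pass to a subsequence of the rows along which $\nu_n$ converges pointwise to a measure $\nu$, and let $\alpha=\|\nu\|$. There is then an escaping sequence $(v_n)$, supported in $[2,\infty)$, with
\[
\|\nu_n-\nu-(1-\alpha)v_n\|\to0.
\]
Pass to a further subsequence of the rows so that both sequences $((\pi_e)_*v_n)_n$ satisfy the conclusion of Lemma \ref{lem:Dlarge}.

Let $i$ be even and large. In particular let $t_{i-1}\ge2/\eps$ and $\nu(i,\infty)\le\eps/4$. Let $h$ be the average in the statement and let $f=\min_rf^{n_r}_{j_r}$. On the support of the $r$-th summand put $\iota=\max(i,\kappa^{n_r}_{j_r})$.

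Lemma \ref{lem:average} gives $f+1\in\cT$ and (E1). On each of the $m$ summands the set $\{\iota\le l\}$ equals $\{\rho<t_{l+1}\}$. As $m\le t_{l+1}$, this gives (E2). For $l>i$ the set $\{\iota\ge l\}$ equals $\{\rho\ge t_l\}$, so \eqref{eq:greedy} gives (E3). Finally, for sparse indices $v_{n_r}$ is supported in $(i,\infty)$ and $(\kappa^{n_r}_{j_r})_*u^{n_r}_{j_r}$ is within $\eps/2$ of $\nu+(1-\alpha)v_{n_r}$. Hence
\[
\Big\|\iota_*h-\alpha\delta_i-\frac{1-\alpha}m\sum_{r\le m}v_{n_r}\Big\|\le\frac\eps2+2\nu(i,\infty)\le\eps.
\]
Since $\frac1m\sum_r(\pi_e)_*v_{n_r}\in D_i$, this gives (E4).
\end{proof}

\begin{thm}\label{thm:models}
Let $1<p<\infty$, $N\in\N$ and $\theta>0$. There is an equivalent norm on $\ell_p$ such that every asymptotic model $(e_n)$ has successive blocks $z_1,\dots,z_N$ which are $(1+\theta)$-equivalent to the unit vector basis of $\ell_\infty^N$.
\end{thm}
\begin{proof}
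Choose $\eps$ so small that $\zeta=N\big((18\eps)^{1/p}+(18\eps)^{1-1/p}\big)$ satisfies $1+\zeta\le(1+\theta)(1-\zeta)$. Split the even $i\ge2$ with $t_i\ge1/\eps$ into infinite sets $U_1,\dots,U_N$. Let $A_r$ be the set of unit vectors $x\in\ell_p$ with $|x|^p\in E_i$ for some $i\in U_r$. Let $x^*=\operatorname{sign}(x)|x|^{p-1}$ be the norming functional of $x$, and define
\[
\|y\|'=\max\Big(\frac{\|y\|_p}N,\ \sup\{|x^*(y)|\mid x\in A_1\cup\dots\cup A_N\}\Big).
\]
By Lemma \ref{lem:Edisjoint} and Fact \ref{fact:holder}, $|x^*(y)|\le\zeta/N$ when $x$ and $y$ lie in different sets $A_r$. So for any $y_r\in A_r$ and any scalars with $\max_r|c_r|=1$,
\begin{equation}\label{eq:cube}
1-\zeta\le\Big\|\sum_{r\le N}c_ry_r\Big\|'\le1+\zeta.
\end{equation}

Let $(x^n_j)$ generate the asymptotic model $(e_n)$ of $(\ell_p,\|\cdot\|')$. After passing to a subsequence within each row, there are numbers $\beta_n>0$ and finitely supported unit vectors $y^n_j\in\ell_p$ such that $\|x^n_j-\beta_ny^n_j\|_p\to0$ and $(|y^n_j|^p)_j$ escapes. Passing to subsequences does not alter the limits in Definition \ref{defin:model} taken along sparse tuples.

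Use Lemma \ref{lem:Elarge} with one large $i$ from each $U_r$. It gives successive finite sets $F_1,\dots,F_N$ of rows such that $|F_r|^{-1/p}\sum_{n\in F_r}y^n_{j_n}\in A_r$ for sparse $(j_n)$. Taking limits in \eqref{eq:cube} shows that the blocks $z_r=|F_r|^{-1/p}\sum_{n\in F_r}e_n/\beta_n$ are as required.
\end{proof}

Normalized blocks of the unit vector basis of $\ell_p$ are $1$-equivalent to that basis. So, given $C$, for large $N$ none of these asymptotic models is $C$-equivalent to it. This answers the question of \cite{HO}.

\section{Labels}\label{sect:labels}

For this section fix $K,N\in\N$. Let $\cP_K$ be the set of $h\in\cP$ supported in $[2^K,\infty)$.

A \emph{parameter} is a pair $(r,r')\in\{0,\dots,K-1\}^2$. Given a parameter, put $R=2^r$ and $\lambda_j=2^{r'+jK}$ for $j\ge1$. For $h\in\cP_K$ fix an $R$-optimal function $f$, chosen independently of $r'$. For $e\in\{1,2\}$ let
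\[
\Psi^e(n)=\max\big\{h\{g\le f-e\}\mid g\in\cT_n\big\}.
\]
Choose $g^e_j\in\cT_{\lambda_j}$ attaining $\Psi^e(\lambda_j)$, and let $A^e_j$ be the set of $k\in\supp h$ with $g^e_j(k)\le f(k)-e$. Considering $\min(g,g^e_j)$ we see that
\begin{equation}\label{eq:cover}
h\big(\{g\le f-e\}\setminus A^e_j\big)\le\Psi^e(2\lambda_j)-\Psi^e(\lambda_j)\qquad\text{for all }g\in\cT_{\lambda_j}.
\end{equation}

\begin{defin}
For $k\in\supp h$ and $e\in\{1,2\}$ let
\[
L^e_h(k)=\min\big(\{k\}\cup\{\lambda_j\mid k\in A^e_j\}\big).
\]
The \emph{defect} of $h$ is
\[
\Delta(h)=\Phi_R(h)-\Phi_{2R}(h)+\sum_{e=1}^2\sum_{j\ge1}\big(\Psi^e(2\lambda_j)-\Psi^e(\lambda_j)\big).
\]
\end{defin}

Note that $2^K\le L^e_h(k)\le k$. By \eqref{eq:one}, the sum of $\Phi_R(h)-\Phi_{2R}(h)$ over all $r$ is at most $1$. For fixed $r$ and $e$, the sum of $\Psi^e(2\lambda_j)-\Psi^e(\lambda_j)$ over all $r'$ and $j$ telescopes and is at most $1$. So for a uniformly random parameter
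\begin{equation}\label{eq:defect}
\Ex\,\Delta(h)\le3/K.
\end{equation}
The next two lemmas hold for each fixed parameter.

\begin{lem}\label{lem:agree}
For $h,h'\in\cP_K$ and $e\in\{1,2\}$,
\[
(h\wedge h')\{L^e_h\ne L^e_{h'}\}\le\Delta(h)+\Delta(h').
\]
\end{lem}
\begin{proof}
Let primes denote the objects belonging to $h'$. Remove the set $\{f'<f\}$ and all the sets $\{g'^e_j\le f-e\}\setminus A^e_j$. By \eqref{eq:gain} and \eqref{eq:cover} their union has $h$-mass at most $\Delta(h)$. Do the same with $h$ and $h'$ exchanged. At every remaining common point $k$ of the supports $f(k)=f'(k)$, and $k\in A^e_j$ if and only if $k\in A'^e_j$.
\end{proof}

\begin{lem}\label{lem:drop}
Let $h\in\cP_K$ and let $Q\ge2^K$ be an integer. There are a set $S$ of at most $4Q$ integers and a set $X$ with $h(X)\le\Delta(h)$ such that, for all integers $x\ge Q$ and all $k\in\supp h\setminus X$ with $k>x^4$:
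\begin{enumerate}
\item If $(x,k]\cap S=\emptyset$, then $L^1_h(k)\le x^4$.
\item If $(x,k]\cap S=\emptyset$ and $L^1_h(k)\le Q$, then $L^2_h(k)\le x^4$.
\item $L^2_h(k)>Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $g_0=f$ and $g_e=\min\{g^e_j\mid\lambda_j\le Q\}$ for $e=1,2$. All three functions belong to $\cT_{2Q}$, and
\begin{equation}\label{eq:low}
L^e_h(k)\le Q<k\quad\text{implies}\quad g_e(k)\le f(k)-e.
\end{equation}
Let $S$ be the set of starting points of $g_0$ and $g_1$. For $\lambda_j\ge2Q$ put $x_j=\lfloor\lambda_j/(2Q)\rfloor$. Let $\bar g\in\cT$ be the restriction of $g_2+1$ to $[2Q,\infty)$. Let $X$ be the union of $\{\bar g<f\}$ and all the sets
\[
\big\{g_{e-1}^{[x_j]}\le f-e\big\}\setminus A^e_j\qquad(e=1,2,\ \lambda_j\ge2Q).
\]
Since $g_{e-1}^{[x_j]}\in\cT_{\lambda_j}$, inequalities \eqref{eq:gain} and \eqref{eq:cover} give $h(X)\le\Delta(h)$.

Under the hypothesis of item $(e)$, for $e=1$ or $e=2$, we have $g_{e-1}(k)\le f(k)-(e-1)$. For $e=2$ this is \eqref{eq:low}. Let $j$ be least with $\lambda_j\ge2Qx$. Then $x_j\ge x$ and $\lambda_j\le2^K\cdot2Qx\le x^4$. By Lemma \ref{lem:start},
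\[
g_{e-1}^{[x_j]}(k)\le g_{e-1}^{[x]}(k)=g_{e-1}(k)-1\le f(k)-e.
\]
As $k\notin X$, it follows that $k\in A^e_j$. Hence $L^e_h(k)\le x^4$.

If (3) failed, \eqref{eq:low} would give $\bar g(k)<f(k)$, because $k\ge2Q$. This is excluded by $k\notin X$.
\end{proof}

We now iterate. Let $\Xi$ be the set of sequences $\xi=(\xi_1,\dots,\xi_N)$ of parameters. A \emph{word} is a sequence of at most $N$ letters from $\{1,2\}$.

\begin{defin}
Let $h\in\cP_K$ and $\xi\in\Xi$. The \emph{labels} $\ell_\sigma(k)$ of a point $k\in\supp h$, and the measures $h_\sigma\in\cP_K$, are defined for all words $\sigma$ by
\[
\ell_\emptyset(k)=k,\qquad h_\sigma=(\ell_\sigma)_*h,\qquad \ell_{\sigma e}(k)=L^e_{h_\sigma}\big(\ell_\sigma(k)\big).
\]
For $|\sigma|<N$, the maps $L^e_{h_\sigma}$ and the defect $\Delta(h_\sigma)$ are formed with the parameter $\xi_{|\sigma|+1}$.
\end{defin}

Write $\Pb_h$ and $\Ex_h$ for probability and expectation when $\xi$ is uniform in $\Xi$ and $k$ is chosen independently with law $h$. Put
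\[
\eta=3\cdot2^N/K.
\]
The measure $h_\sigma$ does not depend on $\xi_{|\sigma|+1}$. So \eqref{eq:defect} gives
\begin{equation}\label{eq:total}
\sum_{|\sigma|<N}\Ex\,\Delta(h_\sigma)\le\eta.
\end{equation}

\begin{lem}\label{lem:stable}
Let $F$ be a function of the family $(\ell_\sigma)_\sigma$ of all labels, with values in $[0,1]$. Then for $h,h'\in\cP_K$
\[
|\Ex_hF-\Ex_{h'}F|\le\tfrac12\|h-h'\|+4\eta.
\]
\end{lem}
\begin{proof}
Both $h$ and $h'$ exceed $h\wedge h'$ by mass $\frac12\|h-h'\|$. Fix $\xi$. If a common point has different families of labels for $h$ and $h'$, then $\ell_\sigma=\ell'_\sigma$ and $\ell_{\sigma e}\ne\ell'_{\sigma e}$ at this point, for some $\sigma$ and $e$. The image under $\ell_\sigma$ of the restriction of $h\wedge h'$ to $\{\ell_\sigma=\ell'_\sigma\}$ is at most $h_\sigma\wedge h'_\sigma$. So by Lemma \ref{lem:agree} the points in question have, for given $\sigma$ and $e$, $(h\wedge h')$-mass at most $\Delta(h_\sigma)+\Delta(h'_\sigma)$. Sum over $\sigma$ and $e$, average over $\xi$ and use \eqref{eq:total}.
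\end{proof}

\section{Test trees}\label{sect:trees}

For this section fix $H\in\N$.

\begin{defin}
A \emph{test tree} of height $H$ is a finite set $s\subseteq\N$, arranged as a rooted tree with levels $0,\dots,H$, such that:
\begin{enumerate}
\item A node $n$ of level less than $H$ has exactly $n$ children.
\item The nodes of each level are smaller than those of the next level.
\item If $n<n'$ have the same level, the children of $n$ are smaller than those of $n'$.
\end{enumerate}
The \emph{weight} $w(n)$ of a node is the product of the reciprocals of its proper ancestors. We put $z(s)=\sum w(n)\delta_n$, where the sum is over the nodes of level $H$.
\end{defin}

The set $s$ determines the tree. Every infinite subset of $\N$ has exactly one initial segment which is a test tree. Each level has total weight $1$, so $z(s)\in\cP$. For a set $V$ of nodes let $w(V)$ be the sum of their weights.

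\begin{lem}\label{lem:replace}
Every infinite $I\subseteq\N$ contains a test tree $s$ with the following property. For each set $V$ of non-root nodes of $s$ there is a test tree $s_V\subseteq I\setminus V$ with $\|z(s)-z(s_V)\|\le2w(V)$.
\end{lem}
\begin{proof}
Build a larger tree level by level, from the elements of $I$ in increasing order, giving each node $n$ of level less than $H$ exactly $n$ consecutive \emph{pairs} of children. Descending from the root and keeping one member of each pair yields a test tree. For $s$, always keep the smaller member. For $s_V$, keep the smaller member unless it lies in $V$. A leaf of $s$ whose branch avoids $V$ is a leaf of $s_V$ of the same weight. The other leaves of $s$ have total weight at most $w(V)$.
\end{proof}

\begin{lem}\label{lem:zones}
Assign to each test tree $s$ a nonnegative measure $y_s$ on $\N$, with $\sup_s\|y_s\|<\infty$. Let $\eta>0$ and $b:\N\to\N$. For every sufficiently large $M_0$ there are integers $n_i,M_i$, $i\ge1$, with
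\[
\max\big(M_{i-1}^4,\,b(M_{i-1})\big)<n_i\le M_i,
\]
such that the following holds. Put $Z(n_i)=(M_{i-1}^4,M_i]$. For every test tree $s\subseteq\{n_1,n_2,\dots\}$ the measure $y_s$ has mass at most $\eta$ outside
\[
Z(s)=[1,M_0]\cup\bigcup_{n\in s}Z(n).
\]
\end{lem}
\begin{proof}
Fix a nonprincipal ultrafilter on $\N$. For a proper initial segment $s$ of a test tree, let $y_s$ be the pointwise limit of $y_{s\cup\{n\}}$ along the ultrafilter. This recursion is well founded, since every infinite set begins with a test tree. All these measures are finite.

Put $\eta_i=2^{-i-2}\eta$ and let $M_0$ satisfy $y_\emptyset(M_0,\infty)\le\eta_0$. At stage $i$ choose $n_i>\max(M_{i-1}^4,b(M_{i-1}))$ so that $y_{s\cup\{n_i\}}$ and $y_s$ differ on $[1,M_{i-1}^4]$ by at most $\eta_i$ in norm, for every $s\subseteq\{n_1,\dots,n_{i-1}\}$ which is a proper initial segment of a test tree. Then choose $M_i\ge n_i$ so that $y_s(M_i,\infty)\le\eta_i$ for every $s\subseteq\{n_1,\dots,n_i\}$ for which $y_s$ is defined.

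Let $s\subseteq\{n_1,n_2,\dots\}$ be a test tree. The complement of $Z(s)$ is the union of the intervals $J_i$, where $J_i=(M_{i-1},M_{i-1}^4]$ if $n_i\in s$ and $J_i=(M_{i-1},M_i]$ otherwise. Put $s'=s\cap\{n_1,\dots,n_{i-1}\}$. We have $J_i\subseteq[1,M_{j-1}^4]$ for every $n_j\in s\setminus s'$. Adding these elements one at a time gives
\[
y_s(J_i)\le y_{s'}(J_i)+\sum_{j\ge i}\eta_j\le2\eta_{i-1}.
\]
The sum of these bounds is $\eta$.
\end{proof}

We call $Z(n)$ the \emph{zone} of $n$, and $[1,M_0]$ the \emph{initial zone}.

\section{Uniformly continuous maps of measures}\label{sect:maps}

\begin{thm}\label{thm:measures}
For every modulus $\omega$ there are sets $A,B\subseteq\cP$, at distance at least $1/12$, with the following property. If $\mu:\cP\to\cP$ has modulus $\omega$ and maps escaping sequences to escaping sequences, then the range of $\mu$ meets both $A$ and $B$.
\end{thm}

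The proof takes up this section. We may assume that $\omega$ is concave, by replacing it with the least concave majorant of $\min(\omega,2)$. Put $\gamma=1/1000$. Choose $d\in\N$, then $N$, then $K$ so that
\[
\omega(2/d)\le\gamma,\qquad N=d^3,\qquad \eta=\frac{3\cdot2^N}K\le\frac\gamma{5d^2}.
\]
A shift of coordinates identifies $\cP$ with $\cP_K$. So it suffices to find $A,B\subseteq\cP_K$ which work for maps $\mu:\cP\to\cP_K$.

\begin{defin}
For $h\in\cP_K$, $\xi\in\Xi$ and $k\in\supp h$ let
\[
\Lambda=\max\{\ell_\sigma(k)\mid\text{the letter $1$ occurs exactly $d$ times in $\sigma$}\}.
\]
Let $G(h)=\Ex_h\,h[1,\Lambda)$ be the expected mass to the left of $\Lambda$. Put
\[
A=\{h\mid G(h)\le1/100\},\qquad B=\{h\mid G(h)\ge1/10\}.
\]
\end{defin}

The masses which $h$ and $h'$ give to any set differ by at most $\frac12\|h-h'\|$. With Lemma \ref{lem:stable} this gives $|G(h)-G(h')|\le\|h-h'\|+\gamma$. So $A$ and $B$ are at distance at least $1/12$.

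Now let $\mu$ be given. We use the following construction twice, once with $H=1$ and once with $H=d^2$. For a test tree $s$ of height $H$ and $\tau\in\{0,\frac1d,\frac2d,\dots,1\}$ put
\[
h^{\tau,s}=\mu\big(\tau\delta_1+(1-\tau)z(s)\big),\qquad
y_s=\frac1{|\Xi|}\sum_{\xi,\tau,\sigma}(h^{\tau,s})_\sigma .
\]
Since $\mu$ preserves escaping sequences, there is a function $b$ such that $\min\supp u>b(M)$ implies $\min\supp\mu(u)>M$. Apply Lemma \ref{lem:zones} to $y_s$, $\eta$ and $b$, with
\[
M_0\ge\max\big(2^K,\ \max\supp\mu(\delta_1),\ 4dH2^N|\Xi|\big).
\]
Then fix a test tree $s\subseteq\{n_1,n_2,\dots\}$ as in Lemma \ref{lem:replace}. Write $h^\tau$ for $h^{\tau,s}$ and $\Pb_\tau$ for $\Pb_{h^\tau}$.

An integer has \emph{level} $l$ if it lies in the zone of a node of $s$ of level $l$. Let $Q_l$ be the largest such integer, and put $Q_{-1}=M_0$. By the choice of $b$ and $M_0$,
\begin{equation}\label{eq:ends}
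\supp h^0\subseteq(Q_{H-1},\infty),\qquad\supp h^1\subseteq[1,Q_{-1}].
\end{equation}

\begin{lem}\label{lem:typical}
For each $\tau$ the following statements hold simultaneously with $\Pb_\tau$-probability at least $1-7\gamma$.
\begin{enumerate}
\item All labels lie in $Z(s)$.
\item The labels meet the zones of fewer than $dH$ non-root nodes.
\item If $|\sigma|<N$ and $\ell_\sigma$ has level $l\ge1$, then $\ell_{\sigma1}$ lies in an earlier zone than $\ell_\sigma$, possibly the initial zone.
\item In the situation of \textup{(3)}, either $\ell_{\sigma1}$ has level $l$ or $l-1$, or $\ell_{\sigma2}$ has level $l$ and lies in an earlier zone than $\ell_\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:zones}, statement (1) fails with probability at most $\eta$.

Let $V$ be a set of non-root nodes of $s$. Their zones are disjoint from $Z(s_V)$. So for the measure $h^{\tau,s_V}$ the probability that some label lies in one of these zones is at most $\eta$. Lemmas \ref{lem:stable} and \ref{lem:replace} now give
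\begin{equation}\label{eq:remove}
\Pb_\tau\{\text{some label lies in the zone of a node in $V$}\}\le\omega\big(2w(V)\big)+5\eta.
\end{equation}

Choose $V$ at random, taking each non-root node independently with probability $1/(dH)$. The expected value of $w(V)$ is $1/d$. A given set of $dH$ non-root nodes meets $V$ with probability at least $1/2$. Averaging \eqref{eq:remove} over $V$ and using the concavity of $\omega$, we find that (2) fails with probability at most $2(\omega(2/d)+5\eta)\le4\gamma$.

For each $\xi$, each word with $|\sigma|<N$ and each $l\in\{-1,\dots,H-1\}$, apply Lemma \ref{lem:drop} to $(h^\tau)_\sigma$ with $Q=Q_l$. Call the resulting sets $S_{\xi,\sigma,l}$ and $X_{\xi,\sigma,l}$. By \eqref{eq:total}, the probability that $\ell_\sigma\in X_{\xi,\sigma,l}$ for some $\sigma$ and $l$ is at most $(H+1)\eta$.

Let $V$ now consist of the nodes $n_i\in s$, of any level $l\ge1$, for which $(M_{i-1},M_i]$ meets $S_{\xi,\sigma,l-2}$ for some $\xi$ and $\sigma$. The parent of a node of level $l$ exceeds $Q_{l-2}^4$, so the node has weight at most $Q_{l-2}^{-4}$. Hence
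\[
w(V)\le2^N|\Xi|\sum_{l=1}^H\frac{4Q_{l-2}}{Q_{l-2}^4}\le\frac{4H2^N|\Xi|}{M_0}\le\frac1d .
\]
By \eqref{eq:remove}, some label lies in the zone of a node in $V$ with probability at most $2\gamma$.

These four exceptional events have total probability at most $6\gamma+(H+2)\eta\le7\gamma$. Suppose that none occurs. Let $|\sigma|<N$ and $\ell_\sigma\in Z(n_i)$, where $n_i$ has level $l\ge1$, and put $x=M_{i-1}$. Then $x\ge Q_{l-1}\ge Q_{l-2}$ and $\ell_\sigma>x^4$. Moreover $(x,\ell_\sigma]$ misses $S_{\xi,\sigma,l-2}$, because $n_i\notin V$.

Lemma \ref{lem:drop}(1) gives $\ell_{\sigma1}\le x^4$, which proves (3). If $\ell_{\sigma1}>Q_{l-2}$, then $\ell_{\sigma1}$ has level $l$ or $l-1$. Otherwise Lemma \ref{lem:drop}(2) with $Q=Q_{l-2}$ gives $\ell_{\sigma2}\le x^4$, and Lemma \ref{lem:drop}(3) with $Q=Q_{l-1}$ gives $\ell_{\sigma2}>Q_{l-1}$. This proves (4).
\end{proof}

Call $(\xi,k)$ \emph{typical} if statements (1)--(4) hold.

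\begin{lem}\label{lem:A}
For $H=1$ the measure $h^0$ belongs to $A$.
\end{lem}
\begin{proof}
Let $(\xi,k)$ be typical. Suppose that $\ell_\sigma>Q_0$ for a word $\sigma$ with $d$ letters $1$. Labels do not increase along a word. So the labels belonging to the initial segments of $\sigma$ all have level $1$. By (3) they meet at least $d+1$ zones, contrary to (2). Hence $\Lambda\le Q_0$, and $h^0[1,\Lambda)=0$ by \eqref{eq:ends}. It follows that $G(h^0)\le7\gamma$.
\end{proof}

\begin{lem}\label{lem:B}
For $H=d^2$ one of the measures $h^\tau$ belongs to $B$.
\end{lem}
\begin{proof}
Let $(\xi,k)$ be typical for $h^\tau$, where $k$ has level at least $l$ and $l\ge d$. Build a word, starting from the empty one. Append the letter $1$ if the first alternative in (4) holds, and the letter $2$ otherwise. Stop when $d$ letters $1$ have been used.

Each step moves the label to an earlier zone. A letter $1$ lowers the level by at most one, and a letter $2$ preserves it. So, as long as fewer than $d$ letters $1$ have been used, the labels obtained lie in the zones of distinct non-root nodes. By (2) the word then has length less than $dH=N$, and the construction can continue. It therefore ends, with a label of level at least $l-d$. Thus $\Lambda>Q_{l-d-1}$.

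Put $m_\tau(l)=h^\tau(Q_{l-1},\infty)$. We have shown that
\[
G(h^\tau)\ge\big(m_\tau(l)-7\gamma\big)\big(1-m_\tau(l-d)\big)\qquad\text{for }d\le l\le H.
\]
Suppose that $G(h^\tau)<1/10$ for all $\tau$. Then $m_\tau(l)\ge1/2$ implies $m_\tau(l-d)\ge3/4$. For $\tau<1$ we have $\|h^{\tau+1/d}-h^\tau\|\le\omega(2/d)\le\gamma$, so this in turn implies $m_{\tau+1/d}(l-d)\ge1/2$.

By \eqref{eq:ends}, $m_0(d^2)=1$. After $d$ steps we obtain $m_1(0)\ge1/2$. But \eqref{eq:ends} also says that $m_1(0)=0$.
\end{proof}

Lemmas \ref{lem:A} and \ref{lem:B} prove Theorem \ref{thm:measures}.

\section{Nonlinear distortion theorems}\label{sect:main}

For this section let $1\le p<\infty$, and let $Y$ be the $\ell_p$-sum of a sequence of finite-dimensional normed spaces. Its closed unit ball is $B_Y$.

\begin{thm}\label{thm:nonlinear}
Let $0<c\le2$ and let $\omega$ be a modulus. There are sets $A,B\subseteq B_Y$, at distance at least $(c/3)^p/(192p)$, with the following property. If $\varphi:\Sp\to B_Y$ has modulus $\omega$ and $\|\varphi(x)-\varphi(x')\|_Y\ge c$ for all orthogonal $x,x'$, then the range of $\varphi$ meets both $A$ and $B$.
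\end{thm}
\begin{proof}
For $y=(y_n)\in B_Y$ regard $a_y=(1,\|y_1\|^p,\|y_2\|^p,\dots)$ as a measure on $\N$. The mean value theorem and H\"older's inequality give $\|a_y-a_{y'}\|\le2p\|y-y'\|_Y$.

For a finite measure $a$ of mass at least $1$ and $0<\beta\le1$, let $a^\beta$ consist of the last $\beta$ units of mass of $a$:
\[
a^\beta(n)=\min\big(a(n),\,(\beta-a(n,\infty))_+\big).
\]
If $a\le a'$, then $a'^\beta-a^\beta\le a'-a$. Both $a^\beta$ and $a'^\beta$ have mass $\beta$, so $\|a^\beta-a'^\beta\|\le2\|a-a'\|$. Passing through $a\vee a'$ extends this inequality to all $a,a'$.

Take $\beta=\frac12(c/3)^p$ and put
\[
W(y)=\big(a_y^{2\beta}-a_y^{\beta}\big)/\beta.
\]
This is a probability measure. It vanishes at $n$ as soon as $a_y[n,\infty)\le\beta$, so it has finite support. The map $W:B_Y\to\cP$ is Lipschitz with constant $8p/\beta$. If $a_y[n,\infty)\ge2\beta$, then $W(y)$ is supported in $[n,\infty)$.

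Given $\varphi$, define $\mu:\cP\to\cP$ by $\mu(u)=W(\varphi(\sqrt u))$. Since $\|\sqrt u-\sqrt{u'}\|_2^2\le\|u-u'\|$, the map $\mu$ has the modulus $\omega'(t)=(8p/\beta)\,\omega(\sqrt t)$, which does not depend on $\varphi$.

Suppose that $\mu$ maps some escaping sequence to one which does not escape. Then there are an $n$ and infinitely many disjointly supported $u_j$ with $\min\supp\mu(u_j)<n$. The vectors $\varphi(\sqrt{u_j})$ then lie at distance less than $(2\beta)^{1/p}=c/3$ from the unit ball of one finite-dimensional subspace of $Y$. By compactness two of them are at distance less than $c$. This is impossible, since the vectors $\sqrt{u_j}$ are orthogonal.

So Theorem \ref{thm:measures} applies to $\mu$. The preimages under $W$ of the two sets which it provides for $\omega'$ are at distance at least $\beta/(96p)$, and both meet the range of $\varphi$.
\end{proof}

\begin{thm}\label{thm:general}
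Let $\mathrm M=(M;\de)$ be a metric space which embeds uniformly into $B_Y$. Suppose that there is a uniformly continuous map $\psi:\Sp\to M$ with
\[
\inf\{\de(\psi x,\psi x')\mid x\perp x'\}>0.
\]
Then $\mathrm M$ is not oscillation stable.
\end{thm}
\begin{proof}
Let $\chi:M\to B_Y$ be a uniform embedding. As $\alpha$ ranges over the isometric embeddings of $\mathrm M$ into itself, the maps $\chi\circ\alpha\circ\psi$ satisfy the hypotheses of Theorem \ref{thm:nonlinear} with one modulus $\omega$ and one constant $c$. Let $A,B$ be the sets given by that theorem. The distance from $\chi(x)$ to $A$ is a bounded uniformly continuous function of $x\in M$. Its oscillation on every copy of $\mathrm M$ is at least the distance between $A$ and $B$.
\end{proof}

The space $\ell_2$ embeds uniformly into its own unit sphere, by means of the positive definite kernel $\exp(-\|x-y\|_2^2)$; see \cite[Chapter 8]{BL}. Taking $Y=\ell_2$ we conclude:

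\begin{thm}\label{thm:final}
If\/ $\Sp$ embeds uniformly into a metric space $\mathrm M$ and $\mathrm M$ embeds uniformly into $\ell_2$, then $\mathrm M$ is not oscillation stable.
\end{thm}

\section{Examples}

By Theorem \ref{thm:final} none of the following spaces is oscillation stable, in its usual metric or in any uniformly equivalent one.

\begin{enumerate}
\item The sphere $\Sp$, and every subset of $\ell_2$ which contains a uniformly embedded copy of it.
\item The unit spheres and balls of $\ell_p$ and $L_p[0,1]$ for $1\le p<\infty$. The Mazur map makes them uniformly homeomorphic to those of $\ell_2$; see \cite[Chapter 9]{BL}. For $p=1$ there are nonlinear isometric self-embeddings even in the usual metric, such as $x\mapsto(x^+,x^-)$.
\item The measure algebra of Lebesgue measure on $[0,1]$. Indicator functions embed it uniformly into $L_2$. Conversely, if $(g_n)$ are independent standard Gaussian variables, then $x\mapsto\{\sum_nx_ng_n>0\}$ embeds $\Sp$ uniformly into it.
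\end{enumerate}

Neither hypothesis of Theorem \ref{thm:general} can be omitted. The Urysohn sphere contains a rescaled copy of $\Sp$ and is oscillation stable \cite{NS}. It has a bi-Lipschitz embedding into the ball of $c_0$ by Aharoni's theorem \cite{Ah}, so $Y$ cannot be replaced by $c_0$.

Nor can $\Sp$ be replaced by the family of all finite-dimensional spheres. Let $M$ be the union of the unit spheres of mutually orthogonal subspaces of $\ell_2$ of dimensions $1,2,3,\dots$, and let $F$ be bounded and uniformly continuous on $M$. Milman's theorem gives spheres of unbounded dimension, lying in different subspaces, on each of which $F$ is almost constant. Infinitely many of the constants are close together, and the union of the corresponding spheres contains a copy of $M$. So $M$ is oscillation stable.

We have not characterized the oscillation stable metric spaces, even among subsets of $\ell_2$. The last example is disconnected, which suggests the next case to decide.

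\begin{question}
Is there a connected oscillation stable subset of $\ell_2$ with more than one point?
\end{question}

\end{document}
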